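\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\en}{\mathfrak e}
\newcommand{\hc}{\dot H^{s_c}}
\newcommand{\jp}[1]{\langle #1\rangle}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Generalized NLS on $\R$ at the critical regularity]{Global existence and scattering at the critical regularity for generalized nonlinear Schr\"odinger equations on $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing equation $iu_t+u_{xx}=|u|^{2k}u$, $k\ge3$, with large data in the scaling-critical space $\dot H^{1/2-1/k}(\R)$. We prove that the solution is global if the critical norm of the data decays at spatial infinity at some power rate, however slow, and that it scatters if in addition the mass is finite. No extra regularity and no \emph{a priori} bound on the solution are assumed. The proof combines an almost conservation law that tolerates forcing with a finite speed of propagation property for large nonlinear interactions.
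\end{abstract}

\maketitle

\section{Introduction}
This paper is about large solutions of the defocusing nonlinear Schr\"odinger equation on the line,
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=|u|^{2k}u,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
with $k\ge3$ an integer. The rescaling
\begin{equation}\label{scaling}
u(t,x)\mapsto\lambda^{-1/k}u(\lambda^{-2}t,\lambda^{-1}x)
\end{equation}
maps solutions to solutions and preserves the $\hc$ norm, where $s_c:=\frac12-\frac1k$. The local theory reaches down to this regularity \cite{CW,Caz}. The conserved mass $\|u\|_2^2$ and energy
$$
E(u):=\int_\R\en(u)\,dx,\qquad \en(u):=\tfrac12|u_x|^2+\tfrac1{2k+2}|u|^{2k+2},
$$
lie on either side of it, and neither controls the critical norm.

Nakanishi \cite{Nak} proved scattering for data in $H^1$. Colliander, Holmer, Visan, and Zhang \cite{CHVZ} obtained global well-posedness and scattering in $H^s$ for $s>\frac{8k-16}{9k-14}$, and recorded the conjecture that both hold in $\hc$. We reach the regularity $s_c$, for every $k$ and for data of any size, under an arbitrarily weak power-type decay hypothesis.

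\begin{theorem}[Global existence]\label{main}
Let $k\ge3$ and let $u_0\in\hc(\R)$ satisfy
\begin{equation}\label{decay}
\jp x^{\sigma}|\nabla|^{s_c}u_0\in L^2(\R)\quad\text{for some }\sigma>0.
\end{equation}
Then \eqref{nls} has a unique global solution $u\in C(\R;\hc)\cap L^{2k}_{\rm loc}(\R;L^\infty)$.
\end{theorem}

\begin{theorem}[Scattering]\label{scat}
If moreover $u_0\in L^2(\R)$, then $u\in L^{2k}(\R;L^\infty)$, and there are $u_\pm\in H^{s_c}(\R)$ such that
$$
\|u(t)-e^{it\Delta}u_\pm\|_{H^{s_c}}\to0\quad\text{as }t\to\pm\infty .
$$
\end{theorem}

Hypothesis \eqref{decay} does not restrict the local structure of the data. It also carries no subcritical information, since $\||x|^\sigma|\nabla|^{s_c}u_0\|_2$ scales like the $\dot H^{s_c-\sigma}$ norm. In general our solutions do not belong to any $H^s$ with $s>s_c$ at any time. We do not prove the full conjecture: global existence without \eqref{decay} and scattering for data of infinite mass are left open.

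Let us compare with earlier work. For $k=2$ the critical norm is conserved, and the conjecture is a theorem of Dodson \cite{D1}. At non-conserved critical regularities, Kenig and Merle \cite{KM} and Murphy \cite{Mur} proved scattering in higher dimensions under the assumption that the critical norm stays bounded. Recently Su and Zhao \cite{SZ} treated all $s>s_c$ for the cubic equation on $\R^3$, and Wang \cite{Wang} did the same for algebraic nonlinearities on $\R^2$; both exclude the endpoint. Unconditional endpoint results in higher dimensions are known under $L^1$-type hypotheses \cite{D2}, or for radial data with support or outgoing conditions \cite{BDSW}. When $xu_0\in L^2$ one can use the pseudoconformal law, see \cite{Caz}; in the mass-critical case this extends to fractional weights \cite{BC}. Under \eqref{decay} the energy and the pseudoconformal energy may both be infinite.

Here is an outline of the argument. We run the solution up to a small positive time, which we rescale to $1$. By \eqref{decay}, up to an error of subcritical size, the waves of frequency $M$ started within distance $M^{1/2}$ of the origin. At times $t\ge1$ they are therefore near $|x|\sim Mt$. In the spirit of Bourgain's decomposition \cite{Bou}, we collect these outgoing waves, for $M$ above a large threshold $R_0$, into a free solution $w$, and write $u=v+w$. Then $v$ is slightly more regular than $u$ and solves \eqref{nls} with a forcing term.

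Sections~\ref{S:mor} and~\ref{S:ac} give an almost conservation law for the forced equation, in the tradition of the $I$-method \cite{CKSTT}. We use the bilinear virial identity of \cite{CGT,PV}. Pairing high-frequency mass with low-frequency energy, and inducting on the frequency, are ideas of Su and Zhao \cite{SZ}. In one dimension the virial identity degenerates on parallel waves, so the error terms must be shown to have a null structure. This point of view, and the use of normal form corrections, come from Ifrim and Tataru \cite{IT}. We extract the null structure by a pointwise comparison with plane waves.

The obstacle at the endpoint is the forcing. The spacetime norm of $v$ is only bounded by a large power of $R_0$, which the decay of $w$ cannot offset, and part of $v$ may travel along with $w$. In Section~\ref{S:ext} we show that the solution is nevertheless \emph{small}, in a critical norm, outside a cone whose speed is determined by the energy of $v$. By scaling, this speed would be comparable to that of $w$. However, square summability of the critical norm provides values of $R_0$ for which $w$ is faster by a power of $\log R_0$. Section~\ref{S:boot} shows that this margin is enough.

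\section{Preliminaries}
Throughout, $p:=2k\ge6$, $F(u):=|u|^pu$, $\cL:=i\partial_t+\partial_x^2$, and $f^y:=f(\cdot+y)$. We write $\|\cdot\|_r$ for spatial norms and $\|\cdot\|_{q,r}$ for $L^q_tL^r_x$ norms over the time interval under discussion. An \emph{average of translates} of $f$ is its convolution with a kernel of $L^1$ norm $O(1)$.

We normalize frequencies so that $e^{i\xi x}$ has frequency $\xi$. The letters $K,L,M,N,R$ denote dyadic numbers. Fix a smooth even $\varphi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $P_{\le M}$ be the multiplier with symbol $\varphi(\xi/M)$, and put $P_{>M}:=1-P_{\le M}$, $P_M:=P_{\le M}-P_{\le M/2}$, and $P_{L<\cdot\le M}:=P_{\le M}-P_{\le L}$. We split $P_M=P_M^++P_M^-$ according to the sign of $\xi$, and abbreviate $f_M:=P_Mf$, and so on. By non-stationary phase, for every $n$,
\begin{equation}\label{kernel}
\begin{aligned}
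&\text{the kernel of $e^{it\Delta}P_{\le M}$ is $O(M\jp{Mx}^{-n})$ for $|x|\ge\tfrac92M|t|$,}\\
&\text{the kernel of $e^{it\Delta}P_{M}$ is $O(M\jp{M^2t}^{-n})$ for $|x|\le\tfrac34M|t|$.}
\end{aligned}
\end{equation}

For a spacetime region $B$ we use the scale-invariant norm
$$
\|u\|_{X(B)}:=\|1_Bu\|_{p,\infty}+\|1_Bu\|_{2p,p},
$$
and we omit $B$ when it is the whole slab.

\begin{lemma}\label{L:str}
{\rm(a)} If $\frac2q+\frac1r=\frac12$ and $2\le r\le\infty$, then $\|e^{it\Delta}f\|_{q,r}\lesssim\|f\|_2$. Also, $\|e^{it\Delta}f\|_X\lesssim\|f\|_{\hc}$.

{\rm(b)} Let $|G|\lesssim|g|^{p+1}$ and let $\mathcal T$ be bounded on $L^1(\R)$ and $L^{p'}(\R)$. Then
$$
\Bigl\|\int_{t_0}^te^{i(t-t')\Delta}\mathcal TG(t')\,dt'\Bigr\|_X\lesssim\|g\|_X^{p+1}.
$$
Suppose that $|I|\le\tau$, $j\ge0$, and $G$ lives on a time interval of length $O(2^j\tau)$ at distance $\gtrsim2^j\tau$ from the interval $I$. Then on $I\times\R$ the bound gains a factor $2^{-j/(2p)}$.
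\end{lemma}

\begin{proof}
The first claim is the Strichartz inequality \cite{Caz}, and the $L^{2p}_tL^p_x$ bound follows by Sobolev embedding. For the $L^p_tL^\infty_x$ bound, combine these with $\|g\|_\infty\lesssim\|g\|_p^\theta\||\nabla|^{s_c}g\|_r^{1-\theta}$, where $1/s_c<r<\infty$ and $\theta/p=(1-\theta)(s_c-1/r)$.

For (b), we have $\|G\|_1\lesssim\|g\|_p^p\|g\|_\infty\in L_t^{2p/(p+2)}$ and $\|G\|_{p'}\lesssim\|g\|_p^{p-1}\|g\|_\infty^2\in L_t^{2p/(p+3)}$. The propagator maps $L^1\to L^\infty$ with norm $O(|t|^{-1/2})$ and $L^{p'}\to L^p$ with norm $O(|t|^{1/p-1/2})$. Now use the Hardy--Littlewood--Sobolev inequality in time, or H\"older's inequality in the separated case.
\end{proof}

Since $\|fg\|_{\dot H^s}\lesssim\|f\|_\infty\|g\|_{\dot H^s}+\|f\|_{\dot H^s}\|g\|_\infty$ for $0\le s<1$, part (a) allows one to solve \eqref{nls} locally by contraction in $C_t\hc\cap L^p_tL_x^\infty$, and the solution lies in $X$. We use the standard consequences; cf.\ \cite{CW,Caz}. On compact subintervals of its lifespan the solution is a locally Lipschitz function of the data. It is also Lipschitz in $L^2$, with a constant depending only on the $L^p_tL^\infty_x$ norms. Membership in $\dot H^s$, $0\le s<1$, persists. Finally, if $\|u\|_{p,\infty}$ is finite on the forward lifespan, then $u$ is forward global and scatters in each of these spaces that contains $u_0$.

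For functions of $(t,x)$ we set
$$
\cA(f,g):=\sup_y\|f^yg\|_{2,2},\qquad \cD(f,g):=\sup_y\|\partial_x(f^y\bar g)\|_{2,2}.
$$
We also need the Peetre-type maximal functions
$$
h^*(x):=\sup_y\frac{|h(x+y)|}{\jp y},\qquad
Q_h(x):=\sup_{y,y'}\frac{|\partial_x(h^y\overline{h^{y'}})(x)|}{\jp y\jp{y'}}.
$$
Convolution with a Schwartz function increases $h^*$ by at most a constant factor. If $h$ has frequency $O(1)$, it is its own convolution with a Schwartz function, and so $h^*(x)^q\lesssim\int\jp y^{-2}|h(x+y)|^q\,dy$ for $q\ge2$. The same reasoning applies to $Q_h$ in the two variables $y,y'$. Hence, for functions of frequency $O(1)$, $m\ge1$, and $q\ge2$,
\begin{equation}\label{peetre}
\|f^*(g^*)^m\|_{2,2}\lesssim\cA(f,|g|^m),\quad \|Q_h\|_{2,2}\lesssim\cD(h,h),\quad\|h^*\|_q\lesssim\|h\|_q.
\end{equation}
The next lemma says that $Q_h$ controls the distance from $h$ to a plane wave.

\begin{lemma}\label{L:plane}
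Let $h\not\equiv0$ be bounded with bounded continuous derivative. Then there is $\xi\in\R$ such that
$$
|h(y)-h(0)e^{i\xi y}|\le4\jp y^2\,\frac{Q_h(0)}{h^*(0)}\quad\text{for all }y\in\R.
$$
\end{lemma}

\begin{proof}
Write $Q=Q_h(0)$ and $H=h^*(0)$. Choose $y_0$ with $|h(y_0)|\ge\frac12\jp{y_0}H$, and let $\zeta:=h'(y_0)/h(y_0)$. Dividing
$|h'(y)\overline{h(y_0)}+h(y)\overline{h'(y_0)}|\le\jp y\jp{y_0}Q$
by $|h(y_0)|$ gives $|h'(y)+\bar\zeta h(y)|\le2\jp yQ/H$. At $y=y_0$ this yields $|\Re\zeta|\le2Q/H^2$. Thus $|h'-i\xi h|\le4\jp yQ/H$ with $\xi:=\Im\zeta$, and we integrate.
\end{proof}

\section{Two interaction Morawetz inequalities}\label{S:mor}
All functions in this section have bounded frequency support and time intervals are compact, so the computations need no regularization.

Suppose $\cL z=\nu F(z)+f$ with $\nu\in\{0,1\}$. Put
$$
\rho:=|z|^2,\qquad j:=\Im(\bar zz_x),\qquad \Pi:=2|z_x|^2-\tfrac12\rho_{xx}+\tfrac{\nu k}{k+1}|z|^{p+2}.
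$$
Then $\rho_t+2j_x=S_0$ and $j_t+\Pi_x=S_1$, with sources
$$
S_0(z,f):=2\Im(\bar zf),\qquad S_1(z,f):=\Re(\bar fz_x-\bar zf_x).
$$
If $\nu=1$, then also
\begin{equation}\label{enlaw}
\partial_t\en(z)+\partial_x\Im\bigl[\bar z_x(z_{xx}-F(z))\bigr]=S_2(z,f):=\Im\bigl(\bar z_xf_x+\overline{F(z)}f\bigr).
\end{equation}
Only the low frequencies of the sources will matter. Fix a dyadic $c\le\frac1{100p}$ and set
$$
\mathcal S_M(z,f):=\|P_{\le cM}S_0(z,f)\|_{1,1}+M^{-1}\|P_{\le cM}S_1(z,f)\|_{1,1}.
$$
Let $\chi$ be a real even Schwartz function with $\|\chi\|_2=1$ and frequency at most $c/4$. Let $\psi_L(x):=L\chi(Lx)^2$ and $\Psi_L(x):=\int_{-\infty}^x\psi_L$. For integrable $S$ and $M\ge L$ we have $\Psi_L*S=\Psi_L*P_{\le cM}S$. If $g$ has frequency $O(L)$ and $q\ge2$, then
\begin{equation}\label{unsmooth}
|g|^q\lesssim\int L\jp{Ly}^{-2}(\psi_L*|g|^q)^y\,dy,
\end{equation}
because $\psi_1*\jp\cdot^{-2}\gtrsim\jp\cdot^{-2}$.

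\begin{proposition}[Mass against momentum]\label{P:mm}
Let $M_2\le M_1$ and $\Lambda\ge1$. For $i=1,2$, let $z_i$ have frequency $O(M_i)$ and solve $\cL z_i=\nu_iF(z_i)+f_i$, with $\|z_i\|_{\infty,2}\lesssim a_i$ and $\mathcal S_{M_i}(z_i,f_i)\lesssim\Lambda a_i^2$. Then
$$
\cD(z_1,z_2)^2\lesssim\Lambda M_1a_1^2a_2^2.
$$
\end{proposition}

\begin{proof}
Consider $\iint\Psi_{M_2}(x-x')[j_1(x)\rho_2(x')-\rho_1(x)j_2(x')]\,dx\,dx'$. This quantity, and the time integral of the source terms in its derivative, are $O(\Lambda M_1a_1^2a_2^2)$. The rest of the derivative is
$$
\iint\psi_{M_2}(y)\bigl[\Pi_1\rho_2^y+\rho_1\Pi_2^y-4j_1j_2^y\bigr]\,dx\,dy\ge2\int\psi_{M_2}(y)\|\partial_x(z_1\overline{z_2^y})\|_2^2\,dy.
$$
Here we integrated by parts and dropped the nonnegative potential terms. The same bound holds for every translate of $z_2$. Apply \eqref{unsmooth} in the variable $y$.
\end{proof}

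\begin{proposition}[Mass against energy]\label{P:me}
There is a dyadic $\kappa=\kappa(k)\le c$ with the following property. Let $L\le\kappa M$ and $\Lambda\ge1$. Suppose that $z$ has frequencies in $[M/4,4M]$ or in $[-4M,-M/4]$, and that
$$
\|z\|_{\infty,2}\lesssim a,\qquad\mathcal S_M(z,\cL z)\lesssim\Lambda a^2.
$$
Suppose that $l$ has frequency at most $2L$, solves $\cL l=F(l)+\cR$, and obeys
$$
\|l\|_{\infty,\infty}^k\le L,\qquad\sup_tE(l)\lesssim\mathcal E,\qquad\|P_{\le cL}S_2(l,\cR)\|_{1,1}\lesssim\Lambda\mathcal E.
$$
Then $\cA(z,\en(l)^{1/2})^2\lesssim\Lambda M^{-1}a^2\mathcal E$.
\end{proposition}

\begin{proof}
We treat positive frequencies. Call the left-hand side $\Theta$, which is finite, and let $\mathfrak f$ be the flux of $l$ in \eqref{enlaw}. Differentiating $\iint\Psi_L(x-x')\rho^y(x)\en(l)(x')\,dx\,dx'$ gives
$$
\Bigl|\iint\bigl[2(\psi_L*j^y)\,\en(l)-(\psi_L*\rho^y)\,\mathfrak f\bigr]\,dx\,dt\Bigr|\lesssim\Lambda a^2\mathcal E.
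$$
The product of $z$ with a translate of $\chi(L\,\cdot)$ has frequencies at least $M/8$. By Plancherel, $\psi_L*j\ge\frac M8\psi_L*\rho$. Moreover $|\mathfrak f|\le|l_x||l_{xx}|+L|l_x||l|^{k+1}$, and $L^{-1}l_{xx}$ is an average of translates of $l_x$. So the flux term is $O(L\Theta)$. By \eqref{unsmooth}, $M\Theta\lesssim L\Theta+\Lambda a^2\mathcal E$, where the constant in front of $L\Theta$ depends only on $k$. This proves the claim for small $\kappa$.
\end{proof}

\section{Almost conservation law}\label{S:ac}
Fix $s\in(s_c,\frac12)$. In this section implicit constants depend only on $k$ and $s$. Given a large $N$, define for $L\ge1$
$$
a_L:=L^{-1}\max(1,L/N)^{1-s},\qquad\eps_L:=L^{s_c}a_L,\qquad b_L:=(La_L)^{\frac2{k+2}}.
$$
The numbers $\eps_L\le1$ decrease geometrically and $La_L$ is nondecreasing. From $b_L=L^{1/k}\eps_L^{2/(k+2)}$ we get
\begin{equation}\label{num}
b_L^k\le\eps_LL,\qquad b_L^{k-2}a_L^2\le\eps_L^2,\qquad L^{1/2}a_L\le b_L.
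\end{equation}
The role of the $I$-operator is played by the norm
$$
\|f\|_Y:=\|f_{\le1}\|_{p+2}+\sup_{L\ge N}(La_L)^{-1}\|\partial_xf_{\le L}\|_2.
$$
If $\|f\|_Y\lesssim1$, then for all $L\ge1$
\begin{equation}\label{Ybds}
E(f_{\le L})\lesssim(La_L)^2,\qquad\|f_L\|_2+\|f_{>L}\|_2\lesssim a_L,\qquad\|f_{\le L}\|_\infty\lesssim b_L.
\end{equation}
For the potential energy, sum the Bernstein bounds $\|f_M\|_{p+2}^{p+2}\lesssim(Ma_M)^2\eps_M^p$. For the last estimate use $\|g\|_\infty^{k+2}\lesssim E(g)$.

\begin{proposition}[Almost conservation with forcing]\label{P:ac}
There is $\eta=\eta(k,s)>0$ such that the following holds for every $\beta\ge1$ and all $N\ge N_0(k,s,\beta)$. Let $J=[t_0,T]$, and let $v\in C(J;\hc\cap\dot H^s)\cap L^p_tL^\infty_x$ solve $\cL v=F(v)+\Phi$ with
$$
\|v(t_0)\|_Y+\|\Phi\|_{L^1_tY}\le\eta.
$$
Assume either
$$
{\rm(i)}\ \ |J|\le N^\beta\qquad\text{or}\qquad{\rm(ii)}\ \ \|v(t_0)\|_2+\|\Phi\|_{1,2}\le N^\beta .
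$$
Then
\begin{equation}\label{acconc}
\|v\|_{L^\infty_tY}\lesssim1,\qquad\|v_{>L}\|_X\lesssim\eps_L\ \ (L\ge N),\qquad\|v\|_{p,\infty}\le N^{C(k,\beta)}.
\end{equation}
\end{proposition}

The proof occupies the rest of this section. The function $\sup_{L\ge N}(La_L)^{-2}E(v_{\le L}(t))$ is continuous in $t$ and is $O(\eta^2)$ at $t_0$. By a continuity argument we may assume
\begin{equation}\label{boot}
E(v_{\le L}(t))\le(La_L)^2\quad\text{for all }L\ge N,\ t\in J,
\end{equation}
provided we improve this by a factor of two. In particular $\|v(t)\|_Y\lesssim1$, so $v(t)$ obeys \eqref{Ybds}.

The linearization of $F$ about the low frequencies contains an antilinear term, whose contribution to the mass source we cannot integrate. It is nonresonant, and we remove it by a change of unknown. Let $\mu:=c\kappa$ and let $L_0$ be a large constant. For $L\ge L_0$ put
\begin{gather*}
W_L:=k|v_{\le\mu L}|^{p-2}v_{\le\mu L}^2,\qquad q_L^\pm:=\tfrac12\partial_x^{-2}P_L^\pm\bar v,\qquad z_L^\pm:=P_L^\pm v-W_Lq_L^\pm .
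\end{gather*}
Then $z_L^\pm$ has frequencies in $\pm[L/4,4L]$ and $\|z_L^\pm\|_2\lesssim a_L$. Writing $G:=F(v)+\Phi$, we compute
\begin{equation}\label{Lz}
\cL z_L^\pm=P_L^\pm G-W_LP_L^\pm\bar v+\tfrac12W_L\partial_x^{-2}P_L^\pm\bar G-(\cL W_L)q_L^\pm-2\partial_xW_L\,\partial_xq_L^\pm .
\end{equation}
In $\cL W_L$ we always substitute $\partial_tv_{\le\mu L}=i\partial_x^2v_{\le\mu L}-iP_{\le\mu L}G$. Also,
$$
\cL v_{\le L}=F(v_{\le L})+\cR_L,\qquad\cR_L:=P_{\le L}G-F(v_{\le L}).
$$
We measure all the sources at frequency $L$ by
$$
Z_L:=a_L^{-2}\sum_\pm\mathcal S_L(z_L^\pm,\cL z_L^\pm)+(La_L)^{-2}\|P_{\le cL}S_2(v_{\le L},\cR_L)\|_{1,1},
$$
and we set $\Lambda_L:=1+\sup_{M\ge L}Z_M$. With $v$ held fixed, these sources are affine functions of $G$.

\begin{lemma}\label{L:crude}
A summand $G'$ of $G$ contributes $O(\|G'\|_{L^1_tY})$ to $Z_L$. Moreover, $\Lambda_{L_0}\lesssim1+\|v\|_{p,\infty}^p$.
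\end{lemma}

\begin{proof}
By \eqref{num} and \eqref{Ybds}, the terms of \eqref{Lz} containing $G'$ are $O(a_L\|G'\|_Y)$ in $L^2$. By H\"older, $\|S_2(v_{\le L},P_{\le L}G')\|_1\lesssim(La_L)^2\|G'\|_Y$. This gives the first claim. The terms without $G$ obey the same bounds with $\|v\|_\infty^p$ in place of $\|G'\|_Y$. Finally $\|F(v)\|_Y\lesssim\|v\|_\infty^p$, as one sees by writing $F(v)=F(v_{\le L})+O(\|v\|_\infty^p|v_{>L}|)$ for $L=1$ and $L\ge N$.
\end{proof}

\begin{lemma}\label{L:bil}
Let $L\ge L_0$, $\Lambda:=\Lambda_L$, and $M\gg L$. Then
\begin{align}
\cA\bigl(v_M,\en(v_{\le K})^{1/2}\bigr)^2&\lesssim\Lambda M^{-1}a_M^2(Ka_K)^2&&(L\le K\le\kappa M),\label{B1}\\
(Mb_M)^2\|W_Mq_M^\pm\|_{2,2}^2&\lesssim\Lambda Ma_M^4,\label{B2}\\
\cD(v_M,v_K)^2&\lesssim\Lambda Ma_M^4&&(K\sim M),\label{B3}\\
\|v_M\|_{6,\infty}^6&\lesssim\Lambda Ma_M^6,\label{B4}\\
\cA\bigl(v_M,|v_{\le K}|^{k+1}\bigr)^2&\lesssim\Lambda Ma_M^4&&(K\sim M).\label{B5}
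\end{align}
\end{lemma}

\begin{proof}
Proposition~\ref{P:me} gives \eqref{B1} with $z_M^\pm$ in place of $v_M$. Now $|W_M|\lesssim\eps_M^2M^2$, and $M^2q_M^\pm$ is an average of translates of $\overline{v_M}$. So the correction $W_Mq_M^\pm$ is absorbed by the left-hand side when $L_0$ is large.

Next, $|W_M|\lesssim b_M^{k-1}|v_{\le\mu M}|^{k+1}$ and $b_M^k\le M$. Hence \eqref{B1} with $K=\mu M$ implies \eqref{B2}.

Proposition~\ref{P:mm} gives \eqref{B3} for $z_M^\pm$ and $z_K^\pm$. To estimate the corrections, bound the derivative by $O(M)$, one factor $Wq$ by \eqref{B2}, and the other factor by $O(b_M)$ in $L^\infty$. Estimate \eqref{B4} follows from \eqref{B3} and
\begin{equation}\label{GN}
\|g\|_\infty^6\lesssim\|g\|_2^2\,\|\partial_x|g|^2\|_2^2.
\end{equation}

For \eqref{B5}, the frequencies up to $\kappa M$ are covered by \eqref{B1}. The remaining $O(1)$ dyadic pieces are handled by H\"older and the following bound for $K\sim M$:
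$$
\|v_K\|_{p+4,p+4}^{p+4}\le\|v_K\|_{\infty,2}^2\|v_K\|_{6,\infty}^6\|v_K\|_{\infty,\infty}^{p-4}\lesssim\Lambda Ma_M^4\eps_M^p.\qedhere
$$
\end{proof}

We now feed these bounds back into the sources.

\begin{lemma}\label{L:rec}
There is a constant $C_1$ such that $Z_L\lesssim\eta+\eps_L^2\Lambda_{L/C_1}$ for $L\ge C_1L_0$.
\end{lemma}

\begin{proof}
Put $\Lambda:=\Lambda_{L/C_1}$ and $\eps:=\eps_L$. By Lemma~\ref{L:crude}, $\Phi$ contributes $O(\eta)$. For the rest we use \eqref{scaling} to move the frequency $L$ to $1$, and rescale $a_M$ and $b_M$ accordingly. The numbers $Z$ and $\eps$, and the estimates \eqref{num} and \eqref{B1}--\eqref{B5}, are unchanged. Now $a_1=\eps$ and $b_1\le1$. We must show that the sources, after applying $P_{\le c}$, are $O(\Lambda\eps^4)$ in $L^1_{t,x}$. With $A:=2/\kappa$, write
$$
F(v)=F(v_{\le A})+\sum_{M>A}\bigl[F(v_{\le M})-F(v_{\le M/2})\bigr].
$$

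\noindent\textbf{Step 1: the terms $M>A$.} The function $G$ enters the sources only through smooth multipliers supported in $[-2,2]$. These annihilate the term $F'(v_{\le cM})v_M$, where $F'$ denotes the real differential. So we may replace the $M$th summand by a function $G_M$ with
\begin{equation}\label{GM}
|G_M|\lesssim|v_M|H_M,\qquad H_M:=\sum_{cM\le K,K'\le M}|v_K||v_{\le K'}|^{p-1}.
\end{equation}
By \eqref{B5} and \eqref{num},
\begin{equation}\label{HM}
\|H_M\|_{2,2}\lesssim b_M^{k-2}(\Lambda M)^{1/2}a_M^2\le(\Lambda M)^{1/2}\eps_M^2.
\end{equation}
The coefficients multiplying the $G$ terms in the sources are $O\bigl((\partial_xv_{\le2})^*+(v_{\le2}^*)^{k+1}\bigr)$. By Cauchy--Schwarz, \eqref{peetre}, and \eqref{B1}, the total contribution is at most a constant times
$$
\sum_{M>A}\cA\bigl(v_M,\en(v_{\le2})^{1/2}\bigr)\|H_M\|_{2,2}\lesssim\Lambda\sum_{M>A}\eps\,a_M\eps_M^2\lesssim\Lambda\eps^4.
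$$

\noindent\textbf{Step 2: expansion of the remaining part.} Let $l:=v_{\le\mu}$ and $h:=v_{\mu<\cdot\le A}$. In the sources we substitute
$$
G=F(l+h),\qquad P_1^\pm v=P_1^\pm h,\qquad P_1^\pm\bar v=P_1^\pm\bar h,\qquad v_{\le1}=l+P_{\le1}h.
$$
Each $P_{\le c}S_i$ becomes a finite sum of translation-invariant multilinear expressions in $l,\bar l,h,\bar h$, of total degree $p+2$, $2p+2$, or $3p+2$. Applying $P_{\le2A}$ to every input changes nothing, so we may take their kernels to be Schwartz.

The terms of degree $0$ or $1$ in $h$ vanish. For $S_0$ and $S_1$, this is because $z_1^\pm$ is linear in $h$ and \eqref{Lz} vanishes at $h=0$. For $S_2$, note that $\cR_1$ vanishes at $h=0$. Its linear part $P_{\le1}(F'(l)h)-F'(l)P_{\le1}h$ has no frequencies below $\frac12$, so its contribution of degree one is removed by $P_{\le c}$.

Put $V:=l^*+h^*\lesssim1$. Since $P_{>c}h=\sum_{c<M\le A}v_M$ and $\mu=c\kappa$, Lemma~\ref{L:bil} and \eqref{peetre} give
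\begin{equation}\label{three}
\|h^*V^{k+1}\|_{2,2}+\|Q_h\|_{2,2}+\|(l_x)^*(P_{>c}h)^*\|_{2,2}\lesssim\Lambda^{1/2}\eps^2.
\end{equation}
The terms of total degree at least $2p+2$ are $O((h^*)^2V^{2p})$, so they are acceptable.

\noindent\textbf{Step 3: the null structure.} Let $T(l,h)$ be the part of some $P_{\le c}S_i$ of total degree $p+2$ and degree $n\ge2$ in $h$. Regard it as a function of arbitrary bounded inputs. We claim that, for constants $\alpha,\alpha'\in\mathbb C$,
\begin{itemize}
\item[(a)] $T(l,h)=0$ if both inputs have frequency at most $2c$;
\item[(b)] $T(\alpha,h)=0$ if $n=2$;
\item[(c)] $T(\alpha,\alpha'e^{i\xi x})=0$ for every $\xi\in\R$.
\end{itemize}
In case (a), $P_1^\pm h=0$ and $\cR_1=0$. When $l=\alpha$, the expressions of total degree $p+2$ are $P_{\le c}$ applied to
\begin{gather*}
S_i\bigl(P_1^\pm h,\ P_1^\pm F(\alpha+h)-k|\alpha|^{p-2}\alpha^2P_1^\pm\bar h\bigr)\quad(i=0,1),\\
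\Im\bigl(\overline{\partial_xP_{\le1}h}\ \partial_x[P_{\le1}F(\alpha+h)-F(\alpha+P_{\le1}h)]\bigr).
\end{gather*}
In the first line, the part of the second argument that is linear in $h$ equals $(k+1)|\alpha|^pP_1^\pm h$, and $S_i(z,rz)=0$ for real constants $r$. In the second line the bracket has no linear part. This proves (b).

For (c) we may assume $|\xi|>2c$, by (a). Expand $F(\alpha+\alpha'e^{i\xi x})$ in powers of $e^{i\xi x}$. Only the first harmonic gives a contribution that survives $P_{\le c}$, and its coefficient is a real multiple of $\alpha'$. So both expressions vanish.

We now estimate $T(l,h)$ at a point, which we take to be $0$. Let $\alpha:=l(0)$, so that $|l(y)-\alpha|\le\jp y^2(l_x)^*(0)$. Split $h=P_{\le c}h+P_{>c}h$. By (a), the difference $T(l,h)-T(\alpha,h)$ is a sum of terms each containing a factor $l-\alpha$ and a factor $P_{>c}h$. If $n=2$, then $T(\alpha,h)=0$ by (b). If $n\ge3$, then (c) and Lemma~\ref{L:plane} give $|T(\alpha,h)|\lesssim Q_h(h^*)^{n-2}(l^*)^{p+2-n}$. In all cases
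$$
|T(l,h)|\lesssim\bigl[(l_x)^*(P_{>c}h)^*+Q_h\bigr]\,h^*V^{p-1}.
$$
As $p-1\ge k+1$, the lemma follows from \eqref{three} and Cauchy--Schwarz.
\end{proof}

From now on $\Lambda:=1+\sup_{M\ge N^{3/4}}Z_M$. For $L\ge N^{1/2}$ we have $\eps_L^2\le N^{-1/2}$, so Lemma~\ref{L:rec} gives $\Lambda_L\le C+CN^{-1/2}\Lambda_{L/C_1}$. Iterating this from $N^{3/4}$ down to $N^{1/2}$ and using Lemma~\ref{L:crude}, we find, for some $c'>0$,
\begin{equation}\label{iter}
\Lambda\lesssim1+N^{-c'\log N}\|v\|_{p,\infty}^p.
\end{equation}
Thus any polynomial bound on $\|v\|_{p,\infty}$ will do. Interpolating \eqref{B4} with $\|v_M\|_2\lesssim a_M$ and $\|v_M\|_\infty\lesssim M^{1/2}a_M$ gives $\|v_M\|_{p,\infty}^p\lesssim\Lambda\eps_M^p$ and $\|v_M\|_{2p,p}^{2p}\lesssim\Lambda\eps_M^{2p}$. Hence
\begin{equation}\label{highX}
\|v_{>L}\|_X\lesssim\Lambda^{1/p}\eps_L\qquad(L\ge N).
\end{equation}

\begin{lemma}\label{L:low}
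We have $\|v_{\le N}\|_{p,\infty}^p\le N^{C(k,\beta)}\Lambda$.
\end{lemma}

\begin{proof}
Let $l:=v_{\le N}$. Since $\|l\|_{\infty,\infty}\lesssim1$, case (i) is immediate. In case (ii) we have $\|v\|_{\infty,2}\le N^\beta$. We write $\lessapprox$ for inequalities that lose a power of $N$ depending on $k$ and $\beta$.

Let $\Theta:=\Lambda+\mathcal S_N(l,\cR_N)$, which is finite. Apply Proposition~\ref{P:mm} to the pairs $(l,l)$ and $(z_M^\pm,l)$, and use \eqref{B2}. This gives
$$
\cD(l,l)^2\lessapprox\Theta,\qquad\cD(v_M,l)^2\lessapprox\Theta Ma_M^2\quad(M>N).
$$
Put $U:=v_{\le AN}$. Using also \eqref{B3}, \eqref{GN}, and $3k\ge8$, we obtain
\begin{equation}\label{Ubd}
\cD(U,U)^2+\|U\|_{6,\infty}^6+\|U\|_{3k,3k}^{3k}\lessapprox\Theta.
\end{equation}
It therefore suffices to prove $\Theta\lessapprox\Lambda$.

The forcing contributes $\lessapprox1$ to $\mathcal S_N(l,\cR_N)$. For $M>AN$ the product $v_M^y\bar l$ has frequency $\sim M$, so $\cA(v_M,l)\lessapprox(\Theta/M)^{1/2}a_M$. By \eqref{GM} and \eqref{HM}, the term $F(v)-F(U)$ contributes $\lessapprox(\Theta\Lambda)^{1/2}$. What remains is
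$$
T(U):=S_i\bigl(P_{\le N}U,\ P_{\le N}F(U)-F(P_{\le N}U)\bigr),\qquad i=0,1.
$$
Rescale $N$ to $1$. The expression $T$ vanishes on plane waves, so $|T(U)|\lesssim Q_U(U^*)^p$ by Lemma~\ref{L:plane}. It also vanishes on functions of frequency at most $2c$, so $|T(U)|\lesssim(U_{>c})^*(U^*)^{p+1}$. Taking the geometric mean,
$$
|T(U)|\lesssim Q_U^{1/2}\bigl[(U_{>c})^*(U^*)^{k+1}\bigr]^{1/2}(U^*)^{3k/2}.
$$
By H\"older, \eqref{peetre}, \eqref{B5}, and \eqref{Ubd}, its $L^1_{t,x}$ norm is $\lessapprox\Theta^{1/4}\Lambda^{1/4}\Theta^{1/2}$. Altogether $\Theta\lessapprox\Theta^{3/4}\Lambda^{1/4}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ac}]
By \eqref{highX} and Lemma~\ref{L:low}, $\|v\|_{p,\infty}^p\le N^C\Lambda$. Inserting this in \eqref{iter} gives $\Lambda\lesssim1$ for large $N$, and \eqref{acconc} follows. For $L\ge N$, \eqref{enlaw} and Lemma~\ref{L:rec} now yield
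$$
|E(v_{\le L}(t))-E(v_{\le L}(t_0))|\le(La_L)^2Z_L\lesssim(La_L)^2(\eta+\eps_N^2).
$$
This improves \eqref{boot} when $\eta$ is small and $N$ is large.
\end{proof}

\section{An exterior estimate}\label{S:ext}
We show that a solution is small outside a sufficiently fast cone, however large its spacetime norm is inside. The reason is that slow waves cannot leave the cone, while the energy bound leaves too little mass in the fast waves for them to interact strongly.

Given $J=[t_0,T]\subset[0,\infty)$ and $R$, an \emph{exterior box of size} $\tau>0$ is a set
$$
B=\bigl([t-\tau,t]\cap J\bigr)\times[x-R\tau,x+R\tau],\qquad t\in J,\quad|x|\ge10Rt+2R\tau .
$$

\begin{proposition}[Exterior estimate]\label{P:ext}
There is $\delta_0=\delta_0(k)>0$ with the following property. Let $u=v+w$ solve the equation in \eqref{nls} on $J$, where $\cL w=0$. Suppose that, for some $R'\ge R$ and $\delta\le\delta_0$,
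\begin{gather}
\sup_{t\in J}E(v_{\le R'}(t))\le\delta^2R^{2-2s_c},\qquad\|w\|_{\infty,\infty}\le\delta R^{1/k},\label{E1}\\
\|v_{>R'}\|_X+\|w_{>R}\|_X+\|e^{i(t-t_0)\Delta}u_{\le R}(t_0)\|_{X(\{|x|\ge10Rt\})}\le\delta.\label{E2}
\end{gather}
Then $\|u\|_{X(B)}\lesssim\delta$ for every exterior box $B$ of size at least $R^{-2}$.
\end{proposition}

\begin{proof}
By scaling we may take $R=1$. Put $b:=\delta^{2/(k+2)}$, so that $b^{p+1}\le\delta\le b$. By \eqref{E1},
\begin{equation}\label{ptw}
|u|\lesssim b+|v_{>R'}|.
\end{equation}
Let $\Sigma$ be the supremum of $\|u\|_{X(B)}$ over exterior boxes of all sizes. Boxes of size at most $1$ contribute $O(b)$, by \eqref{ptw}. We will show that
\begin{equation}\label{boxest}
\|u\|_{X(B)}\lesssim\delta+\Sigma^{p+1}\quad\text{for boxes of size }\tau\ge1.
\end{equation}
As a function of the endpoint $T$, the number $\Sigma$ is continuous and vanishes at $t_0$, because $u\in X$. So \eqref{boxest} gives $\Sigma\lesssim b$, and a second application of \eqref{boxest} gives the proposition.

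Fix such a box, with parameters $t,x,\tau$, and consider the backward cone
$$
\Omega:=\{(t',x'):\ t_0\le t'\le t,\ |x'-x|\le\tfrac32\tau+5(t-t')\}.
$$
For $j\ge0$ let $\Omega_j$ be its part where $2^j\tau\le\tau+t-t'\le2^{j+1}\tau$. On $\Omega_j$ we have $|x'|-10t'\ge2^{j-1}\tau$. Thus $\Omega_j$ is covered by $O(1)$ exterior boxes of size $2^{j-2}\tau$, and $\|u\|_{X(\Omega_j)}\lesssim\Sigma$. By \eqref{ptw} we can write
$$
F(u)=1_\Omega F(u)+F_1+F_2,\qquad|F_1|\lesssim\delta1_{\Omega^c},\qquad|F_2|\lesssim|v_{>R'}|^{p+1}.
$$
Decompose $u=u_{\le1}+m+v_{>R'}+w_{>1}$, where $m:=Pv$ and $P:=P_{1<\cdot\le R'}$. The last two terms are covered by \eqref{E2}.

For $u_{\le1}$ we use Duhamel's formula from time $t_0$. The free part is covered by \eqref{E2}. By Lemma~\ref{L:str}(b), $F_2$ contributes $O(\delta^{p+1})$ to the $X(B)$ norm, and $1_{\Omega_j}F(u)$ contributes $O(2^{-j/(2p)}\Sigma^{p+1})$. If $(t'',x'')\in B$, $t_0\le t'\le t''$, and $(t',x')\notin\Omega$, then $|x''-x'|\ge\frac12\tau+5(t''-t')$. By \eqref{kernel}, the contribution of $F_1$ is therefore $O(\delta\tau^{-8})$ pointwise on $B$. So $u_{\le1}$ obeys \eqref{boxest}.

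For $m$ we use only the time interval $I$ of the box. By \eqref{E1}, $\|m\|_{H^1}\lesssim\delta$ at each time. Let $\zeta$ be a cutoff adapted to $|x'-x|\le\frac54\tau$ and equal to $1$ for $|x'-x|\le\tau$. Then
$$
\cL(\zeta m)=\bigl[2\zeta'm_x+\zeta''m+\zeta PF_1\bigr]+\zeta P\bigl(1_\Omega F(u)+F_2\bigr).
$$
The bracket is $O(\delta)$ in $L^1(I;L^2)$. For its last term this holds because the kernel of $P$ has $L^1$ norm $O(\tau^{-8})$ outside $[-\frac\tau4,\frac\tau4]$, uniformly in $R'$. By Lemma~\ref{L:str} we can thus write $\zeta m=m_1+m_2$ on $I$, with
$$
\|m_1\|_{4,\infty}+\|m_1\|_{\frac{4p}{p-2},p}\lesssim\delta,\qquad\|m_2\|_X\lesssim\Sigma^{p+1}+\delta^{p+1}.
$$
For $r\in\{p,\infty\}$ we also know $\|\zeta m\|_r\lesssim\delta$ at each time, and so
$$
\|\zeta m\|_r\lesssim\min(\delta,\|m_1\|_r)+\|m_2\|_r.
$$
Since $4\le p$ and $\frac{4p}{p-2}\le2p$, the minimum is $O(\delta)$ in $L^p_t$ when $r=\infty$, and in $L^{2p}_t$ when $r=p$. This proves \eqref{boxest}.
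\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{scat}}\label{S:boot}
By time reversal it is enough to treat positive times. After rescaling, we may assume that the forward lifespan $[0,T_+)$ contains $1$. We argue in one of two settings:
$$
{\rm(i)}\ \ T_+<\infty,\qquad\qquad{\rm(ii)}\ \ u_0\in L^2.
$$
In both we bound $\|u\|_{p,\infty}$ on $[1,T]$ uniformly in $T<T_+$. By the local theory, this rules out (i) and proves scattering in (ii). Constants may now depend on $u$, but not on $T$ or on the parameter $R_0$ chosen below.

We first transfer the decay hypothesis to $f:=e^{-i\Delta}u(1)$.

\begin{lemma}\label{L:loc}
There is $\gamma\in(0,\frac1{12k})$ such that, for all large $M$, some function $f^{(M)}$ supported in $|x|\le M^{s_c}$ satisfies $\|f-f^{(M)}\|_{\hc}\lesssim M^{-2\gamma}$.
\end{lemma}

\begin{proof}
For large $r$ let $g_r:=|\nabla|^{-s_c}P_{>1/r}(1_{[-r,r]}|\nabla|^{s_c}u_0)$. By \eqref{decay}, $|\nabla|^{s_c}u_0\in L^q$ for some $q<2$. Bernstein and Plancherel then give, for some $\sigma'>0$,
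\begin{equation}\label{approx}
\|u_0-g_r\|_{\hc}\lesssim r^{-\sigma'},\qquad\|g_r\|_{H^{s_c}}+\|xg_r\|_{H^{s_c}}\lesssim r^2.
\end{equation}
Let $u_r$ be the solution with data $g_r$, and let $f_r:=e^{-i\Delta}u_r(1)$. By Galilean invariance, replacing $g_r$ by $e^{i\xi x}g_r$ replaces $f_r$ by $e^{i\xi x}f_r$. Lipschitz dependence on the data gives $\|(e^{i\xi x}-1)f_r\|_{H^{s_c}}\lesssim|\xi|r^2$ for small $\xi$. Letting $\xi\to0$, we see that \eqref{approx} also holds for the pair $(f,f_r)$. Finally, $\|(1-\varphi(x/r^3))f_r\|_{H^{s_c}}\lesssim r^{-1}$. Take $f^{(M)}:=\varphi(x/r^3)f_r$ with $2r^3=M^{s_c}$.
\end{proof}

\noindent\textbf{The outgoing waves.} Define $\omega_M:=e^{it\Delta}P_Mf^{(M)}$. The functions $f^{(M)}$ are bounded in $\hc\subset L^k$. Cauchy--Schwarz on $|x|\lesssim M^{s_c}$ and the decay of the kernel of $P_M$ give $\|P_Mf^{(M)}\|_1\lesssim M^{-s_c/2}$. Hence, for $t\ge1$,
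\begin{equation}\label{om1}
\|\omega_M\|_2\lesssim M^{-s_c},\qquad\|\omega_M\|_\infty\lesssim t^{-1/2}M^{-s_c/2},\qquad\|\omega_M\|_X\lesssim M^{-s_c/2}.
\end{equation}
By \eqref{kernel}, for every $n$,
\begin{equation}\label{om2}
|\omega_M|+|\partial_x\omega_M|\lesssim_n(Mt+|x|)^{-n}\quad\text{unless}\quad\tfrac12Mt\le|x|\le5Mt.
\end{equation}

\noindent\textbf{Choice of parameters.} The numbers $R^{s_c-1}\|\partial_xf_{\le R}\|_2$ are square summable over dyadic $R$. So there are arbitrarily large dyadic $R_0$ with
\begin{equation}\label{R0}
R_0^{s_c-1}\|\partial_xf_{\le R_0}\|_2\le(\log R_0)^{-1/2}.
\end{equation}
Below, $o(1)$ refers to $R_0\to\infty$ along these values. Let $s:=s_c+\gamma$ and $\beta:=3/\gamma$. Choose dyadic $\lambda$ and $N$ with
$$
(R_0/\lambda)^{1-s_c}\sim(\log R_0)^{1/4},\qquad N\sim\lambda^\gamma.
$$
With $\eps_L$ as in Section~\ref{S:ac}, put $\theta_M:=1/\eps_{M/\lambda}$ for $M\ge\lambda$. Then
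\begin{equation}\label{theta}
(\log R_0)^{1/4}(M/R_0)^\gamma\lesssim\theta_M\lesssim M^\gamma\qquad(M\ge R_0).
\end{equation}
We decompose
$$
w:=\sum_{M>R_0}\omega_M,\qquad v:=u-w,\qquad\Phi:=F(v+w)-F(v),
$$
so that $\cL v=F(v)+\Phi$.

We may assume that $u$ and $w$ lie in $C_t\dot H^s$, as long as no bound depends on these norms. Indeed, convolve $f$ and all the $f^{(M)}$ with a smooth approximate identity supported in $[-1,1]$. This does not increase the modulus of any Fourier transform, and the estimates above hold uniformly. The corresponding solutions converge to $u$ in $L^p_tL_x^\infty$ on $[1,T]$.

We will apply Proposition~\ref{P:ac} to the rescaling \eqref{scaling} of $v$. The $Y$ norm of $\lambda^{-1/k}g(\cdot/\lambda)$ is
$$
\|g\|_{Y_\lambda}:=\lambda^{\frac1{p+2}-\frac1k}\|g_{\le\lambda}\|_{p+2}+\sup_{L\ge\lambda N}\theta_LL^{s_c-1}\|\partial_xg_{\le L}\|_2.
$$
By Bernstein and Plancherel, it is at most a constant times
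$$
\|g\|_*:=\lambda^{s_c}\|g\|_2+\sup_{L\ge\lambda N}\theta_LL^{s_c}\|g(\cdot+L^{-1})-g\|_2.
$$
Since $\theta_LL^{s_c}$ increases and $\theta_LL^{s_c-1}$ is nonincreasing,
\begin{equation}\label{mono}
\lambda^{s_c}+\theta_LL^{s_c}\min(1,M/L)\lesssim\theta_MM^{s_c}\qquad(L,M\ge\lambda).
\end{equation}

The data for $v$ are $v(1)=e^{i\Delta}f_{\le R_0}+\sum_{M>R_0}e^{i\Delta}P_M(f-f^{(M)})$. By Bernstein, \eqref{R0}, Lemma~\ref{L:loc}, \eqref{theta}, and \eqref{mono},
\begin{align*}
\|v(1)\|_{Y_\lambda}&\lesssim\sum_{M\le\lambda}(M/\lambda)^{\frac1k-\frac1{p+2}}M^{s_c}\|f_M\|_2+(\log R_0)^{-1/4}+\sum_{M>R_0}\theta_MM^{-2\gamma}\\
&=o(1).
\end{align*}

\noindent\textbf{The bootstrap.} Fix a small $\eta'>0$, depending only on $k$ and $s$. We assume
\begin{equation}\label{boot2}
\int_1^T\|\Phi(t)\|_*\,dt\le\eta',
\end{equation}
and prove that the integral is in fact $o(1)$. The integral is continuous in $T$, so \eqref{boot2} then holds for all $T<T_+$, for one fixed large $R_0$.

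In setting (i) the rescaled interval has length at most $\lambda^2T_+\le N^\beta$. In setting (ii) the rescaled $L^2$ norms of the data and the forcing are $O(\lambda^{s_c})$, which is less than $N^\beta$. So Proposition~\ref{P:ac} applies, and on $[1,T]$
\begin{equation}\label{vbds}
\|v\|_{L^\infty_tY_\lambda}\lesssim1,\qquad\|v_{>L}\|_X\lesssim\theta_L^{-1}\ \ (L\ge\lambda N),\qquad\|v\|_{p,\infty}\le N^C.
\end{equation}
By \eqref{om1}, the last bound controls $\|u\|_{p,\infty}$. It therefore only remains to improve \eqref{boot2}.

For each $M>R_0$ we apply Proposition~\ref{P:ext} with
$$
R=M/64,\qquad R'=\max(R,\lambda N),\qquad\delta=C\theta_M^{-1}.
$$
By \eqref{theta}, $\delta=o(1)$ and $\delta\gtrsim M^{-\gamma}$. The hypotheses on $v$ follow from \eqref{vbds} and \eqref{Ybds}, and those on $w$ from \eqref{om1}. For the last term in \eqref{E2}, split $f=(f-f^{(R)})+f^{(R)}$. The first part contributes $O(R^{-2\gamma})$ by Lemma~\ref{L:str}(a), and the second is negligible by \eqref{kernel}.

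Let $U:=|u|+|w|$ and $D_M:=\{\frac14Mt\le|x|\le6Mt,\ 1\le t\le T\}$. For dyadic $\tau\ge1$, the part of $D_M$ with $\tau\le t\le2\tau$ is covered by $O(1)$ exterior boxes of size $\tau$. Also $\|w\|_{X(D_M)}\lesssim M^{-s_c/2}$, by \eqref{om1} and \eqref{om2}. Therefore
\begin{equation}\label{Usmall}
\|U\|_{X(D_M\cap\{\tau\le t\le2\tau\})}\lesssim\theta_M^{-1}.
\end{equation}

We now estimate $\Phi$. For $y=L^{-1}$ with $L\ge\lambda N$, we have $|\Phi|\lesssim|w|U^p$ and
\begin{equation}\label{Phidiff}
|\Phi^y-\Phi|\lesssim|w^y-w|(U+U^y)^p+|w|(U+U^y)^{p-1}|v^y-v|.
\end{equation}
Expand the displayed factors $w$ and $w^y-w$ as sums over $M$. The difference $\omega_M^y-\omega_M$ obeys \eqref{om1} with an extra factor $\min(1,M/L)$. By \eqref{vbds} and \eqref{Ybds}, $\theta_LL^{s_c}\|v^y-v\|_2\lesssim1$. Consider first the points where $x$ or $x+y$ lies outside $D_M$. By \eqref{om2} with $n$ large and $\|U\|_{p,\infty}\lesssim N^C$, they contribute $O(M^{-1})$ to the $M$th term of the integral in \eqref{boot2}. Writing $U_M:=1_{D_M}U$ and using \eqref{mono}, we arrive at
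\begin{align*}
\int_1^T\|\Phi\|_*\,dt\lesssim\sum_{M>R_0}\Bigl[M^{-1}&+M^{-s_c/2}\int_1^Tt^{-1/2}\|U_M\|_\infty^{p-1}\,dt\\
&+\theta_M\int_1^T\min\bigl(\|U_M\|_\infty^p,\ M^{s_c}t^{-1/2}\|U_M\|_{2p}^p\bigr)\,dt\Bigr].
\end{align*}
By \eqref{Usmall} and H\"older, the first integral is $O(\sum_\tau\tau^{1/p-1/2})=O(1)$. For the second, use $\|U_M\|_{2p}^p\le\|U_M\|_p^{p/2}\|U_M\|_\infty^{p/2}$ and \eqref{Usmall}. This bounds it by a constant times
$$
\theta_M^{-p}\sum_{\tau\ge1}\min(1,M^{s_c}\tau^{-1/4})\lesssim\theta_M^{-p}\log M.
$$
Since $p-1\ge5$, \eqref{theta} gives
$$
\int_1^T\|\Phi\|_*\,dt\lesssim R_0^{-s_c/2}+\sum_{M>R_0}\theta_M^{1-p}\log M\lesssim(\log R_0)^{-1/4}=o(1).
$$
This closes the bootstrap and proves Theorems~\ref{main} and~\ref{scat}.\qed

\end{document}
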